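\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\U{\mathcal{U}}
\def\Y{\mathcal{Y}}
\def\HH{\mathscr{H}}
\def\ZZZ{\mathfrak{Z}}
\def\E{\mathbf{E}}
\def\F{\mathbf{F}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Kaplansky's Test Problems for Similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives negative answers to Kaplansky's first two test problems for similarity, and for quasisimilarity, of Hilbert space operators. We show that every countable commutative semigroup embeds in the semigroup of similarity classes under direct sums. The operators can be taken to be subnormal, or compact, or completely non-unitary partial isometries. They are built from multiplication by $z$ on spaces of vector-valued power series, where every intertwining operator is a multiplier. Along the way we compute the Murray--von Neumann monoid of the $C^*$-algebra of a countable finitely separated graph, which answers a question of Ara and Goodearl.

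\vspace{5mm}\noindent{\it Key words and phrases}: similarity, quasisimilarity, test problems, multipliers, weighted shifts, partial isometries, separated graphs
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which laws govern direct sums of Hilbert space operators up to similarity. It does so by turning the question into one about multipliers between spaces of vector-valued functions.

To be precise, all Hilbert spaces here are complex and separable, and we write $S\approx T$ when the bounded operators $S$ and $T$ are similar. A \emph{quasiaffinity} is an injective bounded operator with dense range. The operators $S$ and $T$ are \emph{quasisimilar} if $XS=TX$ and $SY=YT$ for some quasiaffinities $X$ and $Y$. Kaplansky \cite{Kap} proposed three problems as a test of any structure theory. For similarity, the first two read as follows.
\begin{enumerate}
\item[(I)] If each of $S$ and $T$ is similar to a direct summand of the other, is $S\approx T$?
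\item[(II)] If $S\oplus S\approx T\oplus T$, is $S\approx T$?
\end{enumerate}

Kadison and Singer \cite{KS} proved that both answers are yes when similarity is replaced by unitary equivalence. For similarity and quasisimilarity, affirmative results are known in special classes. See Azoff \cite{Azoff} for matrix algebras, Bercovici \cite{Ber} for $C_0$ contractions, and Davidson and Herrero \cite{DH} for bitriangular operators. Cao, Fang, and Jiang \cite{CFJ} relate uniqueness of direct sum decompositions to the $K$-theory of the commutant. The analogous problems have negative answers for abelian groups \cite{Corner} and for Banach spaces \cite{Gow,GM}. We know of no earlier counterexample for Hilbert space operators.

We show that (I) and (II) fail, and that so does every law of this kind that does not follow from commutativity and associativity. Our main result (Theorem \ref{main}) provides, for each countable commutative semigroup $\Sigma$, operators $T_s$, $s\in\Sigma$, such that
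$$T_s\oplus T_t\approx T_{s+t},\qquad\text{and}\qquad T_s\approx T_t\ \text{ only if }\ s=t.$$
These operators can be chosen to be (i) all subnormal; (ii) all compact; or (iii) all completely non-unitary partial isometries, no two of which are quasisimilar. This is an operator analogue of Ketonen's theorem on countable Boolean algebras \cite{Ket}. A reader who wants only a counterexample to (I) and (II) can stop at Example \ref{parity}.

Our approach comes from Garcia, Martin, and Ross \cite{GMR}. They compare two partial isometries by realizing each as multiplication by $z$ on a space of vector-valued analytic functions, and they show that the intertwining operators are multipliers. We run this idea in the opposite direction. We first decide which operators should be the constant terms of multipliers, and then design the spaces accordingly. In this way equivalence of idempotents in a Banach algebra can be encoded as similarity of operators.

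It then remains to find a Banach algebra whose idempotents realize $\Sigma$. For abstract rings this is due to Bergman and Dicks \cite{Berg,BD}. Ara and Goodearl \cite{AG} asked whether the corresponding universal $C^*$-algebras behave in the same way. Particular failures of cancellation in $C^*$-algebras have been obtained by topological methods, notably by R{\o}rdam \cite{Ror}. In Section \ref{universal} we answer the question affirmatively by a convexity argument.

\section{Shifts and multipliers}

We begin with a class of operator-weighted shifts, written as multiplication operators in the manner of Shields \cite{Shields}.

\begin{Definition}
A \emph{scale} is a sequence $E_0\subset E_1\subset\cdots$ of Hilbert spaces, with norms $|\cdot|_n$, such that each inclusion is a contraction and $E_0$ is dense in every $E_n$. Its \emph{model space} $\HH$ consists of the formal power series
$$f=\sum_{n\geqslant0}e_nz^n,\qquad e_n\in E_n,\qquad \|f\|^2:=\sum_{n\geqslant0}|e_n|_n^2<\infty.$$
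We write $f(0)=e_0$. The \emph{shift} of the scale is the contraction $\ZZZ f=zf$ on $\HH$.
\end{Definition}

The polynomials with coefficients in $E_0$ are dense in $\HH$. The following is the form that the multiplier theorem \cite[Theorem 8.1]{GMR} takes in this setting. For related results on operator-weighted shifts, see \cite{Lam}.

\begin{Proposition}\label{mult}
Let $\ZZZ$ and $\ZZZ'$ be the shifts of the scales $(E_n)$ and $(F_n)$.
\begin{enumerate}
\item Suppose that $X$ is bounded and $X\ZZZ=\ZZZ'X$. On polynomials with coefficients in $E_0$, the operator $X$ is multiplication by a series $\sum_kX_kz^k$, where $X_k:E_0\to F_k$ has norm at most $\|X\|$. Moreover,
\begin{align}
|X_0e|_n&\leqslant\|X\|\,|e|_n,&& e\in E_0,\ n\geqslant0,\label{const}\\
(Xf)(0)&=X_0f(0),&& f\in\HH.\label{value}
\end{align}
\item Suppose that $a:E_0\to F_0$ is linear and $|ae|_n\leqslant C|e|_n$ for all $e$ and $n$. Then multiplication by the constant $a$ extends to a bounded operator $\widehat a$ with $\widehat a\ZZZ=\ZZZ'\widehat a$.
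\end{enumerate}
\end{Proposition}

\begin{proof}
For $e\in E_0$, let $X_ke$ be the coefficient of $z^k$ in $Xe$. Then $X(z^ne)=z^nXe$, which is the first assertion. The coefficient of $z^n$ in this series is $X_0e$, and \eqref{const} follows. Formula \eqref{value} holds for polynomials and hence for all $f$. Statement (2) follows from the orthogonality of different powers of $z$ and the density of the polynomials.
\end{proof}

By \eqref{value}, constant terms multiply: $(YX)_0=Y_0X_0$. In particular, $X_0$ is invertible when $X$ is, and its inverse also satisfies an estimate of the form \eqref{const}. Formula \eqref{value} also shows that $X_0$ has dense range when $X$ does.

\section{Systems of norms}

The estimate \eqref{const} is uniform in $n$. We use this uniformity to impose infinitely many conditions on $X_0$.

\begin{Definition}
A \emph{system} $\E$ is a Hilbert space $E$ together with Hilbert space norms $\|\cdot\|_j$, $j\geqslant0$, such that
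$$\|e\|\leqslant\|e\|_j\leqslant(j+1)\|e\|,\qquad e\in E.$$
A \emph{morphism} $a:\E\to\F$ is a linear map with $\|ae\|_j\leqslant C\|e\|_j$, where $C$ does not depend on $e$ or $j$. We write $\E\cong\F$ if there is a bijective morphism whose inverse is a morphism. The system $\E\oplus\F$ has the norms $(\|e\|_j^2+\|f\|_j^2)^{1/2}$.
\end{Definition}

\begin{Theorem}\label{subnormal}
To each system $\E$ one can assign a subnormal operator $\ZZZ_\E$ so that $\ZZZ_{\E\oplus\F}=\ZZZ_\E\oplus\ZZZ_\F$, and so that $\ZZZ_\E\approx\ZZZ_\F$ if and only if $\E\cong\F$.
\end{Theorem}

\begin{proof}
Let $c_0=1$ and $c_j=c_{j-1}/(2(j+1)^2)$, so that $\sum_{k>j}c_k(k+1)^2\leqslant c_j$. Choose integers $n_0<n_1<\cdots$ and radii $r_j\in(0,1)$, in the order $n_0,r_0,n_1,r_1,\dots$, such that $n_0\geqslant 0$ and
$$\sum_{k<j}c_k(k+1)^2r_k^{2n_j}\leqslant c_j,\qquad r_j^{2n_j}\geqslant\tfrac12.$$
These choices do not depend on $\E$. Define a scale by $E_n=E$ and
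$$|e|_n^2=\sum_{j\geqslant0}c_jr_j^{2n}\|e\|_j^2,$$
and let $\ZZZ_\E$ be its shift. This construction respects direct sums. Since $r_j\to1$, the model space consists of $E$-valued analytic functions on the unit disk $\D$, with
$$\|f\|^2=\sum_{j\geqslant0}c_j\int_\T\|f(r_j\zeta)\|_j^2\,\frac{|d\zeta|}{2\pi}.$$
Thus $\ZZZ_\E$ is a restriction of the normal operator that multiplies the $j$th of these $L^2$ spaces by $r_j\zeta$. Hence it is subnormal.

Every morphism satisfies the hypothesis of Proposition \ref{mult}(2), so isomorphic systems have similar shifts. In the other direction, our choices give
$$\tfrac12c_j\|e\|_j^2\leqslant|e|_{n_j}^2\leqslant3c_j\|e\|_j^2.$$
By \eqref{const}, the constant term of every intertwining operator is therefore a morphism. Applying this to a similarity and to its inverse gives $\E\cong\F$.
\end{proof}

The next example already settles (I) and (II). It is modeled on the Banach space of Gowers and Maurey \cite{GM} that is isomorphic to its subspaces of codimension two but not to its hyperplanes.

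\begin{Example}\label{parity}
Index $\ell^2$ by $n\geqslant1$, and let $\Lambda_j$ be the diagonal operator with entries $\min(n,j)$. For $(x,y)\in E=\ell^2\oplus\ell^2$, let $\theta_j(x,y)$ be $x$, $y$, or $(x-y)/\sqrt2$ according as $j\equiv0$, $1$, or $2\pmod3$. The norms
$$\|(x,y)\|_j^2=\|x\|^2+\|y\|^2+\|\Lambda_j\theta_j(x,y)\|^2$$
define a system $\E$. Let $\mathbf{C}$ be the system on $\C$ in which every norm is the absolute value. Since $\min(n,j)\leqslant\min(n+1,j)\leqslant2\min(n,j)$, splitting off the first coordinates of $x$ and $y$ shows that
$$\E\cong\E\oplus\mathbf{C}\oplus\mathbf{C}.$$

Now let $X=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ be a morphism of $\E$ into itself. Testing on $(0,y)$ with $j\equiv0$ shows that the operators $\Lambda_jb$ are uniformly bounded. Hence $\operatorname{diag}(1,2,3,\dots)\,b$ is bounded and $b$ is compact. Testing on $(x,0)$ and on $(x,x)$ shows in the same way that $c$ and $a+b-c-d$ are compact. Thus $X$ is a compact perturbation of $a\oplus a$, and if $X$ is Fredholm then its index is even. An isomorphism $\E\to\E\oplus\mathbf{C}$ followed by the projection onto $\E$ would have index one. Therefore $\E\not\cong\E\oplus\mathbf{C}$.

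Put $T=\ZZZ_\E$, $R=\ZZZ_{\mathbf{C}}$, and $S=T\oplus R$. By Theorem \ref{subnormal},
$$T\approx S\oplus R,\qquad S\oplus S\approx T\oplus T,\qquad S\not\approx T.$$
\end{Example}

\section{Two other models}

Rapidly decreasing weights give us control over quasiaffinities as well. Throughout this section $\omega_n=4^{-n^2}$. The passage from contractions to partial isometries in the next proof is due to Halmos and McLaughlin \cite{HM}.

\begin{Theorem}\label{partial}
To each nonzero system $\E$ one can assign a completely non-unitary partial isometry $V_\E$ with the following properties.
\begin{enumerate}
\item $V_{\E\oplus\F}\approx V_\E\oplus V_\F$, and $V_\E\approx V_\F$ whenever $\E\cong\F$.
\item Suppose that every morphism $\E\to\F$ with dense range has a right inverse that is a morphism. If $XV_\E=V_\F X$ for some quasiaffinity $X$, then $\E\cong\F$.
\end{enumerate}
\end{Theorem}

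\begin{proof}
Since $(n+2)\omega_{n+1}\leqslant\omega_n$, the norms $|e|_n=\omega_n\|e\|_n$ on $E_n=E$ form a scale. Call its shift $Q_\E$. By Proposition \ref{mult}, every morphism is a constant multiplier, and the constant term of every intertwining operator is a morphism.

We claim that if $Y$ commutes with $Q_\E$ and $Y_0=0$, then $Y$ is quasinilpotent. We have $\|Y_ke\|\leqslant\|Y\|\|e\|/\omega_k$. For $n,k\geqslant1$ this gives
$$|Y_ke|_{n+k}\leqslant\frac{(n+k+1)\,\omega_{n+k}}{\omega_n\omega_k}\|Y\|\,|e|_n\leqslant4^{-nk}\|Y\|\,|e|_n.$$
Let $\HH_m$ be the space of series whose first $m$ coefficients vanish. Then $Y\HH_m\subset\HH_{m+1}$. Summing over $k$ shows that $\|Y|_{\HH_m}\|\leqslant2\cdot4^{-m}\|Y\|$ for $m\geqslant1$, and the claim follows. In particular, $Q_\E$ is quasinilpotent.

The operator $C_\E=(2I+Q_\E)/4$ is thus a contraction with spectrum $\{1/2\}$. Put $D=(I-C_\E C_\E^*)^{1/2}$ and
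$$V_\E=\begin{bmatrix}C_\E&D\\0&0\end{bmatrix},\qquad R=\begin{bmatrix}I&C_\E^{-1}D\\0&I\end{bmatrix}.$$
Then $V_\E V_\E^*=I\oplus0$ and $RV_\E R^{-1}=C_\E\oplus0$. So $V_\E$ is a partial isometry with spectrum $\{0,1/2\}$, and it has no unitary summand. Statement (1) follows from the corresponding facts for $Q_\E$.

For (2), an operator intertwining $C_\E\oplus0$ with $C_\F\oplus0$ is block diagonal, because $C_\E$ and $C_\F$ are invertible. Hence there is a quasiaffinity $X$ with $XQ_\E=Q_\F X$. The morphism $X_0$ has dense range, so $X_0b=I$ for some morphism $b$. The operator $X\widehat b-I$ commutes with $Q_\F$ and has constant term zero. By the claim, $X\widehat b$ is invertible. Thus $X$ is surjective, hence invertible, and $X_0$ is an isomorphism of systems.
\end{proof}

To obtain compact operators we let the spaces of the scale grow. Only countably many prescribed morphisms are guaranteed to survive, but that will be enough.

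\begin{Theorem}\label{compact}
Let $(\E_s)$ be a countable family of systems, and let $a_1,a_2,\dots$ be morphisms between members of the family. There are compact shifts $T_s$ with the following properties.
\begin{enumerate}
\item Each $a_i:\E_s\to\E_t$ is a constant multiplier, with $\widehat a_iT_s=T_t\widehat a_i$. Consequently, every polynomial identity among the $a_i$ holds among the $\widehat a_i$.
\item If $T_s\approx T_t$, then $\E_s\cong\E_t$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By induction on $k$, choose finite-dimensional subspaces
$$\{0\}=L_{s,0}\subset L_{s,1}\subset L_{s,2}\subset\cdots$$
with dense union in $E_s$, such that
$$a_iL_{s,k}\subset L_{t,k+1},\qquad a_i^*L_{t,k}\subset L_{s,k+1}$$
whenever $a_i:\E_s\to\E_t$ and $i\leqslant k$. With respect to the spaces $L_{s,k}\ominus L_{s,k-1}$, the $(k,l)$ block of $a_i$ vanishes for $|k-l|>i$. Hence $a_i=\sum_{|d|\leqslant i}a_i^{(d)}$, where the bounded operator $a_i^{(d)}$ consists of the blocks with $k-l=d$.

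Let $B_s$ be the self-adjoint operator equal to $2^k$ on $L_{s,k}\ominus L_{s,k-1}$. For $0<\sigma\leqslant1$, the operator $B_s^{-\sigma}$ is compact, $a_i$ maps $\operatorname{Dom}(B_s^\sigma)$ into $\operatorname{Dom}(B_t^\sigma)$, and
\begin{equation}\label{band}
\|B_t^\sigma a_iB_s^{-\sigma}-a_i\|=\Big\|\sum_{|d|\leqslant i}(2^{\sigma d}-1)a_i^{(d)}\Big\|\leqslant C_i\sigma.
\end{equation}

Put $\sigma_n=1/(n+1)$. Choose integers $0\leqslant j(n)\leqslant n$ that take every nonnegative value infinitely often. Let $T_s$ be the shift of the scale
$$E_{s,n}=\operatorname{Dom}(B_s^{\sigma_n}),\qquad|e|_n=\omega_n\|B_s^{\sigma_n}e\|_{j(n)}.$$
The inclusion $E_{s,n}\subset E_{s,n+1}$ is compact and has norm at most $(n+2)4^{-2n-1}$. Therefore $T_s$ is compact. By \eqref{band},
$$\|B_t^{\sigma_n}a_iB_s^{-\sigma_n}h\|_{j(n)}\leqslant\|a_ih\|_{j(n)}+(n+1)C_i\sigma_n\|h\|\leqslant C_i'\|h\|_{j(n)},$$
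with $C_i'$ independent of $n$. Proposition \ref{mult}(2) now gives (1).

Suppose that $XT_s=T_tX$. For $e\in\operatorname{Dom}(B_s)$, inequality \eqref{const} reads
$$\|B_t^{\sigma_n}X_0e\|_{j(n)}\leqslant\|X\|\,\|B_s^{\sigma_n}e\|_{j(n)}.$$
Fix $j$ and let $n\to\infty$ with $j(n)=j$. By dominated convergence, $B_s^{\sigma_n}e\to e$ and $B_t^{\sigma_n}X_0e\to X_0e$. Hence $\|X_0e\|_j\leqslant\|X\|\|e\|_j$, and $X_0$ extends to a morphism $\E_s\to\E_t$. Applying this to a similarity and to its inverse proves (2).
\end{proof}

\section{Systems from Banach algebras}

We next build systems whose morphisms come from a given Banach algebra. Realizing rings as endomorphism rings was Corner's approach to the test problems for groups \cite{Corner}. Our first step uses a noncommutative version of the weighted Hardy spaces that are algebras \cite{Shields}.

\begin{Proposition}\label{hilb}
Let $\mathcal G$ be a countable subset of a unital Banach algebra. There is a unital subalgebra $\B\supset\mathcal G$ and a norm that makes $\B$ a Hilbert space, such that multiplication is jointly continuous and the unital algebra generated by $\mathcal G$ is dense.
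\end{Proposition}

\begin{proof}
Rescale the elements $g_1,g_2,\dots$ of $\mathcal G$ so that $\sum\|g_i\|^2\leqslant1/2$. Let $\mathcal F$ be the Hilbert space of series $f=\sum_\alpha c_\alpha x^\alpha$ in noncommuting variables $x_1,x_2,\dots$ with
$$\|f\|^2=\sum_\alpha(1+|\alpha|)^2|c_\alpha|^2<\infty,$$
where $|\alpha|$ is the length of the word $\alpha$. Write $f_m$ for the part of $f$ of degree $m$, and $\|\cdot\|_2$ for the unweighted norm. Then $\|f_mh_n\|_2=\|f_m\|_2\|h_n\|_2$. The inequality $1+m+n\leqslant(1+m)+(1+n)$ and Young's inequality give
$$\|fh\|\leqslant\|f\|\sum_n\|h_n\|_2+\|h\|\sum_m\|f_m\|_2\leqslant3\|f\|\|h\|.$$
Since $\sum_\alpha\|g^\alpha\|^2<\infty$, the substitution $x_i\mapsto g_i$ is a bounded homomorphism on $\mathcal F$. Its kernel is a closed ideal. Let $\B$ be its range, with the quotient norm.
\end{proof}

Fix $\mathcal G$ and $\B$. Arrange all positive integer multiples of the pairs
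\begin{equation}\label{pairs}
(1,0),\qquad(0,1),\qquad(1,-1),\qquad(g,-1)\quad(g\in\mathcal G)
\end{equation}
in a sequence $(c_j,d_j)_{j\geqslant0}$. Insert copies of $(0,0)$ so that the map $(x,y)\mapsto xc_j+yd_j$ from $\B\oplus\B$ to $\B$ has norm at most $j$. For an idempotent $p\in\B$, let $\E_p$ be the system on $p\B\oplus p\B$ with
$$\|(x,y)\|_j^2=\|x\|^2+\|y\|^2+\|xc_j+yd_j\|^2.$$
This is a quantitative form of the familiar device of recording operators by their graphs \cite{Bren}.

\begin{Proposition}\label{morph}
Let $p,q\in\B$ be idempotents.
\begin{enumerate}
\item The morphisms $\E_p\to\E_q$ are exactly the maps $(x,y)\mapsto(ax,ay)$ with $a\in q\B p$.
\item A morphism $\E_p\to\E_q$ with dense range has a right inverse that is a morphism.
\end{enumerate}
\end{Proposition}

\begin{proof}
The maps in (1) are morphisms because left and right multiplications commute. Conversely, let $X$ be a morphism and let $(c,d)$ be one of the pairs \eqref{pairs}. If $xc+yd=0$ and $X(x,y)=(x',y')$, then $m\|x'c+y'd\|\leqslant C\|(x,y)\|$ for every positive integer $m$. Hence $x'c+y'd=0$.

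The first three pairs now show that $X=X'\oplus X'$ for a bounded operator $X':p\B\to q\B$. The remaining pairs show that $X'(xg)=X'(x)g$ for $g\in\mathcal G$. By density this holds for all $g\in\B$. Thus $X'$ is left multiplication by $a=X'(p)\in q\B p$.

If $X$ has dense range, there are $x_n\in p\B$ with $ax_n\to q$, and so $ax_nq\to q$. For large $n$, the Neumann series gives an inverse $u$ of $ax_nq$ in $q\B q$. Then $b=x_nqu$ belongs to $p\B q$ and $ab=q$.
\end{proof}

\section{A universal $C^*$-algebra}\label{universal}

Fix a countable set $\mathcal I$. A \emph{graded space} is a finite-dimensional Hilbert space $P=\bigoplus_{i\in\mathcal I}P_i$, and $\dim P$ denotes the vector $(\dim P_i)_{i\in\mathcal I}$. A subspace or a linear map is \emph{graded} if it respects these decompositions. We write $\wt P=P\otimes\ell^2$ and use the same letter for a graded map $c$ and for $c\otimes I$.

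Suppose that we are given countably many pairs $(W_r,W_r')$ of nonzero graded spaces, with dimensions $w_r$ and $w_r'$. Let $M$ be the commutative monoid with generating set $\mathcal I$ and relations $w_r=w_r'$. Each finitely supported vector $w$ of nonnegative integers has a class $[w]\in M$.

Let $\U$ be the set of all families $U=(U_r)$ of unitary operators $U_r:\wt W_r\to\wt W_r'$. This set is nonempty, since all these spaces are infinite-dimensional. Let $p_i$ be the projection of $H=\bigoplus_{i\in\mathcal I}\ell^2$ onto its $i$th summand. After choosing homogeneous orthonormal bases, each $U_r$ becomes a finite matrix. We regard an entry that goes from grade $i$ to grade $j$ as an operator on $H$ that maps $p_iH$ to $p_jH$ and vanishes on the other summands.

\begin{Definition}
$\A$ is the $C^*$-algebra of bounded operator-valued functions on $\U$, with the supremum norm, generated by the constants $p_i$ and the entries of the $U_r$.
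\end{Definition}

A \emph{matrix over $\A$ from $P$ to $Q$} is a matrix whose entries from grade $i$ to grade $j$ lie in $p_j\A p_i$. Its value at $U$ is an operator $\wt P\to\wt Q$. We call it a \emph{polynomial} if it is a finite sum of products
\begin{equation}\label{monomial}
c_l\,U_{r_l}^{\pm1}\,c_{l-1}\cdots c_1\,U_{r_1}^{\pm1}\,c_0,\qquad l\geqslant0,
\end{equation}
in which the $c_k$ are graded maps. The polynomials are dense in the matrices over $\A$ from $P$ to $Q$.

We will show that an invertible matrix from $P$ to $Q$ exists only when $[\dim P]=[\dim Q]$. Given a graded space $N_0$ and multiplicities $m_r\geqslant0$, only finitely many of them nonzero, put
\begin{align*}
N&=N_0\oplus\bigoplus_r\C^{m_r}\otimes(W_r\oplus W_r'),\\
G(U)&=\{0\}\oplus\bigoplus_r\C^{m_r}\otimes\{(\xi,-U_r\xi):\xi\in\wt W_r\}\subset\wt N.
\end{align*}
The first step is the standard realization of a polynomial as a transfer function.

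\begin{Proposition}\label{linear}
Let $a$ be a polynomial from $P$ to $Q$, and let $N_0=P\oplus Q$. There are multiplicities $m_r$ and a graded subspace $K\subset N$ such that, for every $U\in\U$, we have the direct sum decomposition
$$\wt N=\wt Q\dotplus\wt K\dotplus G(U),$$
and the projection onto $\wt Q$ along $\wt K\dotplus G(U)$ agrees with $a(U)$ on $\wt P$.
\end{Proposition}

\begin{proof}
Write $a$ as a sum of products \eqref{monomial}, and let $m_r$ count the occurrences of $U_r^{\pm1}$. Let $\mathbf U:\wt D\to\wt D'$ be the direct sum of all these occurrences. Then $N=P\oplus Q\oplus D\oplus D'$ and $G(U)=\{x-\mathbf Ux:x\in\wt D\}$.

The products with $l=0$ add up to a graded map $\delta:P\to Q$. In the other products, the factors $c_0$ define $\beta:P\to D$, the intermediate factors define $\alpha:D'\to D$, and the factors $c_l$ define $\gamma:D'\to Q$. The operator $\alpha\mathbf U$ is nilpotent, and
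$$a(U)=\delta+\tau\beta,\qquad\text{where }\tau=\gamma\mathbf U(I-\alpha\mathbf U)^{-1}.$$
Set
$$K=\{\xi-\beta\xi-\delta\xi:\xi\in P\}+\{x'-\alpha x'-\gamma x':x'\in D'\}.$$
The element of $\wt K+G(U)$ with parameters $(\xi,x',x)$ has components
$$(\xi,\ x-\beta\xi-\alpha x',\ x'-\mathbf Ux)\in\wt P\oplus\wt D\oplus\wt D'.$$
This correspondence is bijective because $I-\alpha\mathbf U$ is invertible, which proves the decomposition. Finally, consider the operator $\wt N\to\wt Q$ that equals $a(U)$ on $\wt P$, $I$ on $\wt Q$, $\tau$ on $\wt D$, and $\gamma+\tau\alpha$ on $\wt D'$. It annihilates $\wt K$ and $G(U)$, so it is the projection in question.
\end{proof}

Now consider tuples $Y=(c,(Y_r))$, where $c>0$ and $Y_r$ is a Hermitian $m_r\times m_r$ matrix. Call $Y$ \emph{regular} if every $Y_r$ is invertible. Define a graded Hermitian operator on $N$ by
$$J_Y=cI_{N_0}\oplus\bigoplus_rY_r\otimes(I_{W_r}\oplus-I_{W_r'}).$$
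Let $\nu_+$, $\nu_-$, and $\nu_0$ count positive, negative, and zero eigenvalues. The positive spectral subspace of $J_Y$ has dimension
$$d(Y)=\dim N_0+\sum_r\big(\nu_+(Y_r)w_r+\nu_-(Y_r)w_r'\big).$$
For a graded subspace $K\subset N$, let $\Y(K)$ be the set of $Y$ such that the form of $J_Y$ is positive definite on $K$. This set is open and convex, and the regular tuples are dense in it. Comparing dimensions in each grade gives
\begin{equation}\label{nonneg}
d(Y)-\dim K\geqslant0\quad\text{in every coordinate},\qquad Y\in\Y(K).
\end{equation}

The next proof is a separation argument of the kind used for the $S$-procedure of robust control \cite{MT} and for noncommutative sums of squares \cite{McC}.

\begin{Proposition}\label{separate}
If $\wt K\cap G(U)=\{0\}$ for every $U\in\U$, then $\Y(K)$ is nonempty.
\end{Proposition}

\begin{proof}
Suppose not. Then the compressions of the $J_Y$ to $K$ form a convex cone that misses the open cone of positive definite operators on $K$. By separation, there is a nonzero positive semidefinite operator $\rho=\sum_l\eta_l\eta_l^*$, with $\eta_l\in K$, such that $\operatorname{tr}(J_Y\rho)\leqslant0$ for all $Y$.

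Let $\xi=\sum_l\eta_l\otimes e_l\in\wt K$, where $(e_l)$ is orthonormal in $\ell^2$. Denote its components by $\xi_0\in\wt N_0$ and $(\xi_{r,k},\xi_{r,k}')\in\wt W_r\oplus\wt W_r'$, $1\leqslant k\leqslant m_r$. For every $Y$,
$$c\|\xi_0\|^2+\sum_r\sum_{k,l}(Y_r)_{lk}\big(\langle\xi_{r,k},\xi_{r,l}\rangle-\langle\xi'_{r,k},\xi'_{r,l}\rangle\big)\leqslant0.$$
Since the $Y_r$ are arbitrary Hermitian matrices, $\xi_0=0$ and the tuples $(\xi_{r,k})_k$ and $(\xi_{r,k}')_k$ have the same Gram matrix. Both tuples lie in infinite-dimensional spaces, so there is a unitary $U_r$ with $U_r\xi_{r,k}=-\xi_{r,k}'$ for all $k$. Then $0\ne\xi\in\wt K\cap G(U)$, a contradiction.
\end{proof}

\begin{Proposition}\label{quotient}
Let $Y\in\Y(K)$ be regular, and let $R$ be a graded space of dimension $d(Y)-\dim K$. For every $U\in\U$, the quotient $\wt N/(\wt K+G(U))$ is isomorphic to $\wt R$. In particular, if $\wt K+G(U)=\wt N$, then $d(Y)=\dim K$.
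\end{Proposition}

\begin{proof}
Rescaling $N_0$ and changing bases in the spaces $\C^{m_r}$ preserves both the grading and $G(U)$. We may therefore assume that $c=1$ and that each $Y_r$ is diagonal with entries $\pm1$. Let $N_\pm$ be the eigenspaces of $J_Y$. Then
$$G(U)=\{\Gamma y+y:y\in\wt N_-\},$$
where the isometry $\Gamma:\wt N_-\to\wt N_+$ is a direct sum of operators $-U_r^{\pm1}$.

Since $J_Y$ is positive definite on $K$, we have $K=\{x+\kappa x:x\in K_+\}$ for a graded subspace $K_+\subset N_+$ and a graded map $\kappa:K_+\to N_-$ with $\|\kappa\|<1$. Identify $R$ with $N_+\ominus K_+$, and extend $\kappa$ by zero on $R$. The map
$$x+y\mapsto(I-\Gamma\kappa)^{-1}(x-\Gamma y),\qquad x\in\wt N_+,\ y\in\wt N_-,$$
takes $\wt N$ onto $\wt N_+$, has kernel $G(U)$, and takes $\wt K$ onto $\wt K_+$.
\end{proof}

The vector $d(Y)-\dim K$ depends on the regular tuple $Y$. The point of the whole argument is that its class in $M$ does not.

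\begin{Proposition}\label{wall}
The class $[d(Y)-\dim K]\in M$ is the same for all regular $Y\in\Y(K)$.
\end{Proposition}

\begin{proof}
By \eqref{nonneg} we may define, for every $Y\in\Y(K)$,
$$\varphi(Y)=[d(Y)-\dim K]+\sum_r\nu_0(Y_r)[w_r].$$
If $Y'$ is close to $Y$, then $\nu_\pm(Y_r')=\nu_\pm(Y_r)+k_r^\pm$, where $k_r^\pm\geqslant0$ and $k_r^++k_r^-+\nu_0(Y_r')=\nu_0(Y_r)$. Since $[w_r]=[w_r']$,
$$\varphi(Y')=[d(Y)-\dim K]+\sum_r\big(k_r^+[w_r]+k_r^-[w_r']+\nu_0(Y_r')[w_r]\big)=\varphi(Y).$$
No cancellation in $M$ has been used here. Thus $\varphi$ is locally constant on the convex set $\Y(K)$, and hence constant.
\end{proof}

\begin{Theorem}\label{injective}
If there is an invertible matrix over $\A$ from $P$ to $Q$, then $[\dim P]=[\dim Q]$ in $M$.
\end{Theorem}

\begin{proof}
By approximation, there is a polynomial $a$ from $P$ to $Q$ such that $a(U)$ is invertible for every $U$. Take $N$ and $K$ from Proposition \ref{linear}. For every $U$ we then have
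$$\wt N=\wt Q\dotplus\wt K\dotplus G(U)=\wt P\dotplus\wt K\dotplus G(U).$$
Proposition \ref{separate} supplies regular tuples $Y\in\Y(K+P)$ and $Y'\in\Y(K+Q)$. By Proposition \ref{quotient},
$$d(Y)=\dim K+\dim P,\qquad d(Y')=\dim K+\dim Q.$$
Both tuples belong to $\Y(K)$, so Proposition \ref{wall} finishes the proof.
\end{proof}

Theorem \ref{injective} is all that we need for the test problems, but a little more work gives the full answer to the question of Ara and Goodearl. A \emph{finitely separated graph} $(E,C)$ is a directed graph in which the edges leaving each vertex $v$ are partitioned into nonempty finite sets $X$. The monoid $M(E,C)$ is generated by the vertices, with one relation for each $X$ equating $v$ to the sum of the ranges of the edges in $X$. The algebra $C^*(E,C)$ is universal for mutually orthogonal vertex projections and unitary rows that implement these relations.

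For a countable graph these are our $M$ and $\A$. Indeed, the direct sum of any separable representation of the relations with a member of $\U$ is, apart from a null summand, unitarily equivalent to a member of $\U$. Let $\mathcal V(\A)$ denote the monoid of Murray--von Neumann classes of projections in the matrix algebras over $\A$. Ara and Goodearl asked whether the natural map $M(E,C)\to\mathcal V(C^*(E,C))$ is an isomorphism. Their computation of $K$-theory \cite[Theorem 5.2]{AG} shows that \emph{the group $K_0(C^*(E,C))$ is generated by the classes of the vertex projections}, and we use this fact in the next proof.

\begin{Corollary}\label{AGproblem}
For every countable finitely separated graph $(E,C)$, the natural map $M(E,C)\to\mathcal V(C^*(E,C))$ is an isomorphism.
\end{Corollary}

\begin{proof}
Injectivity is Theorem \ref{injective}. For surjectivity, identify a projection with its range, a right $\A$-module, and write $P_\A=\bigoplus_iP_i\otimes p_i\A$. The finite sums of the $p_i$ form an approximate unit. Hence every projection is equivalent to a summand of some $P_\A$, and $K_0(\A)$ is the Grothendieck group of $\mathcal V(\A)$.

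Let $L$ be the range of a projection. By these remarks and the quoted theorem, $L\oplus P_\A\cong Q_\A$ for some graded spaces $P$ and $Q$. Thus $L$ is the cokernel of a matrix $a_0$ from $P$ to $Q$ that has a left inverse $b$. A polynomial $a$ close to $a_0$ equals $(I+(a-a_0)b)a_0$, so it is left invertible and its cokernel is also isomorphic to $L$.

Apply Proposition \ref{linear} to $a$ and put $K'=K+P$. Every $a(U)$ is injective, so $\wt K'\cap G(U)=\{0\}$ and there is a regular $Y\in\Y(K')$. All the maps in the proofs of Propositions \ref{linear} and \ref{quotient} are matrices over $\A$, since the inverses that occur are uniformly convergent Neumann series. The same formulas therefore give module isomorphisms
$$L\cong Q_\A/aP_\A\cong N_\A/(K'_\A+G_\A)\cong R_\A,$$
where $G_\A$ is the sum of the graphs of the $-U_r$ acting on modules, and $\dim R=d(Y)-\dim K'$.
\end{proof}

\section{Similarity classes}

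We can now say which countable semigroups occur among the similarity classes: all the commutative ones.

\begin{Theorem}\label{main}
Let $\Sigma$ be a countable commutative semigroup. There are operators $T_s$, $s\in\Sigma$, such that $T_s\oplus T_t\approx T_{s+t}$ for all $s,t$, while $T_s\not\approx T_t$ for $s\ne t$. They can be chosen to satisfy any one of the following.
\begin{enumerate}
\item Every $T_s$ is subnormal.
\item Every $T_s$ is compact.
\item Every $T_s$ is a completely non-unitary partial isometry, and for $s\ne t$ no quasiaffinity $X$ satisfies $XT_s=T_tX$.
\end{enumerate}
\end{Theorem}

\begin{proof}
In Section \ref{universal}, take $\mathcal I=\Sigma$. Write $\varepsilon_s$ for the basis vectors, and impose the relation $\varepsilon_s+\varepsilon_t=\varepsilon_{s+t}$ for each pair $(s,t)$. The assignment $[\varepsilon_s]\mapsto s$ extends to a homomorphism from $M$ to $\Sigma$ with a zero adjoined. Hence the classes $[\varepsilon_s]$ are distinct.

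The unitary belonging to $(s,t)$ is a row $(v,v')$ with $v\in p_{s+t}\A p_s$ and $v'\in p_{s+t}\A p_t$. Its entries satisfy
\begin{equation}\label{row}
v^*v=p_s,\qquad v'^*v'=p_t,\qquad v^*v'=v'^*v=0,\qquad vv^*+v'v'^*=p_{s+t}.
\end{equation}
Let $\mathcal G$ consist of all the $p_s$, all these entries, and their adjoints. Apply Proposition \ref{hilb} in $\A+\C I$, and put $\E_s=\E_{p_s}$. These systems are nonzero. Left multiplications by $v$, $v'$, $v^*$, and $v'^*$ are morphisms, and \eqref{row} shows that
$$\E_s\oplus\E_t\cong\E_{s+t}.$$

Suppose that $\E_s\cong\E_t$. Proposition \ref{morph}(1) gives $a\in p_t\A p_s$ and $b\in p_s\A p_t$ with $ba=p_s$ and $ab=p_t$. By Theorem \ref{injective}, $[\varepsilon_s]=[\varepsilon_t]$, and so $s=t$.

For (1), take $T_s=\ZZZ_{\E_s}$ and use Theorem \ref{subnormal}. For (2), apply Theorem \ref{compact} to the countably many morphisms given by $v$, $v'$, $v^*$, and $v'^*$. The identities \eqref{row} pass to the corresponding multipliers, so the row $(\widehat v,\widehat v')$ is a similarity of $T_s\oplus T_t$ onto $T_{s+t}$. For (3), take $T_s=V_{\E_s}$. The hypothesis of Theorem \ref{partial}(2) holds by Proposition \ref{morph}(2).
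\end{proof}

\begin{Corollary}
Problems \textup{(I)} and \textup{(II)} have negative answers for subnormal operators, for compact operators, and for partial isometries. They also have negative answers when similarity is replaced by quasisimilarity.
\end{Corollary}

\begin{proof}
Take $\Sigma=\Z/2\Z$, $S=T_0$, and $T=T_1$. Then $S\approx T\oplus T$, $T\approx S\oplus T$, and $S\oplus S\approx T\oplus T$. However, $S\not\approx T$, and in case (3) of Theorem \ref{main} the two operators are not quasisimilar.
\end{proof}

\begin{Example}
Write $T^{(n)}$ for the direct sum of $n\geqslant1$ copies of $T$. Given $m,d\geqslant1$, apply Theorem \ref{main} to the semigroup with one generator $s$ and the relation $ms=(m+d)s$. In each of the three classes we obtain an operator $T$ such that, for $i<j$,
$$T^{(i)}\approx T^{(j)}\iff i\geqslant m\ \text{ and }\ d\text{ divides }j-i.$$
The case $m=1$, $d=2$ gives an operator that is similar to $T\oplus T\oplus T$ but not to $T\oplus T$. In the case $m=2$, $d=1$, the operators $T$ and $S=T\oplus T$ are not similar, although $S^{(n)}\approx T^{(n)}$ for every $n\geqslant2$.
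\end{Example}

\begin{thebibliography}{99}

\bibitem{AG} P. Ara and K. R. Goodearl, \emph{$C^*$-algebras of separated graphs}, J. Funct. Anal. \textbf{261} (2011), 2540--2568.

\bibitem{Azoff} E. A. Azoff, \emph{Test problems for operator algebras}, Trans. Amer. Math. Soc. \textbf{347} (1995), 2989--3001.

\bibitem{Ber} H. Bercovici, \emph{Three test problems for quasisimilarity}, Canad. J. Math. \textbf{39} (1987), 880--892.

\bibitem{Berg} G. M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem{BD} G. M. Bergman and W. Dicks, \emph{Universal derivations and universal ring constructions}, Pacific J. Math. \textbf{79} (1978), 293--337.

\bibitem{Bren} S. Brenner, \emph{Endomorphism algebras of vector spaces with distinguished sets of subspaces}, J. Algebra \textbf{6} (1967), 100--114.

\bibitem{CFJ} Y. Cao, J. Fang, and C. Jiang, \emph{$K$-groups of Banach algebras and strongly irreducible decompositions of operators}, J. Operator Theory \textbf{48} (2002), 235--253.

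\bibitem{Corner} A. L. S. Corner, \emph{Every countable reduced torsion-free ring is an endomorphism ring}, Proc. London Math. Soc. (3) \textbf{13} (1963), 687--710.

\bibitem{DH} K. R. Davidson and D. A. Herrero, \emph{The Jordan form of a bitriangular operator}, J. Funct. Anal. \textbf{94} (1990), 27--73.

\bibitem{GMR} S. R. Garcia, R. T. W. Martin, and W. T. Ross, \emph{Partial orders on partial isometries}, J. Operator Theory \textbf{75} (2016), 409--442. Theorem numbers refer to the arXiv version of January 2015.

\bibitem{Gow} W. T. Gowers, \emph{A solution to the Schroeder--Bernstein problem for Banach spaces}, Bull. London Math. Soc. \textbf{28} (1996), 297--304.

\bibitem{GM} W. T. Gowers and B. Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. \textbf{307} (1997), 543--568.

\bibitem{HM} P. R. Halmos and J. E. McLaughlin, \emph{Partial isometries}, Pacific J. Math. \textbf{13} (1963), 585--596.

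\bibitem{KS} R. V. Kadison and I. M. Singer, \emph{Three test problems in operator theory}, Pacific J. Math. \textbf{7} (1957), 1101--1106.

\bibitem{Kap} I. Kaplansky, \emph{Infinite abelian groups}, University of Michigan Press, Ann Arbor, 1954.

\bibitem{Ket} J. Ketonen, \emph{The structure of countable Boolean algebras}, Ann. of Math. (2) \textbf{108} (1978), 41--89.

\bibitem{Lam} A. Lambert, \emph{Unitary equivalence and reducibility of invertibly weighted shifts}, Bull. Austral. Math. Soc. \textbf{5} (1971), 157--173.

\bibitem{McC} S. McCullough, \emph{Factorization of operator-valued polynomials in several non-commuting variables}, Linear Algebra Appl. \textbf{326} (2001), 193--203.

\bibitem{MT} A. Megretski and S. Treil, \emph{Power distribution inequalities in optimization and robustness of uncertain systems}, J. Math. Systems Estim. Control \textbf{3} (1993), 301--319.

\bibitem{Ror} M. R{\o}rdam, \emph{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

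\bibitem{Shields} A. L. Shields, \emph{Weighted shift operators and analytic function theory}, Topics in operator theory, Math. Surveys, vol. 13, Amer. Math. Soc., Providence, 1974, pp. 49--128.

\end{thebibliography}

\end{document}
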